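\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,geometry}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\Sp}{\mathbb S^2}
\newcommand{\E}{\mathcal E}
\newcommand{\N}{\mathcal N}
\newcommand{\Sl}{S_{\rm line}}
\newcommand{\Spt}{S_{\rm pts}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\ve}{\epsilon}
\newcommand{\pf}{\noindent{\bf Proof.\quad}}
\newcommand{\qed}{\hfill$\Box$\medskip}

\begin{document}
\title{Three dimensional Landau-de Gennes minimizers near disclination lines}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Let $Q_\ve$ minimize the Landau-de Gennes energy in a domain of $\R^3$, with energy of order $|\log\ve|$. As $\ve\to0$, the maps $Q_\ve$ are known to converge to a harmonic map which is smooth away from a network of line defects and a set of point defects. We prove that the point defects cannot accumulate at the lines inside the domain. At every interior point of a line, the limit is asymptotic to a planar defect of degree $\frac12$ whose frame is H\"older continuous. Near the lines, $Q_\ve$ is itself close to such a defect at all scales between $\ve$ and $1$. The main step is a Liouville theorem: the planar defect is the only non-orientable minimizing harmonic map from the complement of a line into $\R P^2$. No energy bound is assumed in this theorem.
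\end{abstract}

\section{Introduction}

Let $\Omega\subset\R^3$ be a bounded Lipschitz domain. The Landau-de Gennes energy of a field $Q$ of symmetric traceless $3\times3$ matrices is
$$E_\ve(Q,\Omega)=\int_\Omega e_\ve(Q),\qquad e_\ve(Q)=\frac12|\nabla Q|^2+\frac1{\ve^2}f(Q),$$
where $f(Q)=k_0-\frac a2{\rm tr}\,Q^2-\frac b3{\rm tr}\,Q^3+\frac c4({\rm tr}\,Q^2)^2$, $a,b,c>0$ and $\min f=0$. The zero set of $f$ is
$$\N=\big\{s_*(n\otimes n-\tfrac13\mathbb I):\ n\in\Sp\big\}\cong\R P^2,\qquad s_*=s_*(a,b,c)>0,$$
and $f$ is comparable to $\dist^2(\cdot,\N)$ near $\N$.

Minimizers with bounded energy were studied by Majumdar-Zarnescu \cite{MZ} and Nguyen-Zarnescu \cite{NZ}. They converge to a minimizing harmonic map. The singularities of this map are isolated by Schoen-Uhlenbeck \cite{SU}, and their tangent maps were classified by Brezis-Coron-Lieb \cite{BCL}. Defects of degree $\frac12$ cost energy of order $|\log\ve|$. In the plane they were analyzed by Bauman-Park-Phillips \cite{BPP}, Golovaty-Montero \cite{GM} and Canevari \cite{C1}. In dimension three they form lines, called disclinations. We work along a sequence $\ve\to0$ under the following assumption.

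\smallskip
\noindent Condition ({\bf H}): $Q_\ve$ minimizes $E_\ve(\cdot,\Omega)$ among maps with the same trace, $\|Q_\ve\|_{L^\infty}\le M$, and $E_\ve(Q_\ve,\Omega)\le M|\log\ve|$.
\smallskip

Canevari \cite[Theorem 1, Proposition 2]{C2} proved that, along a subsequence, there are a relatively closed set $\Sl\subset\Omega$ and a map $Q_0\in H^1_{\rm loc}(\Omega\setminus\Sl,\N)$ with the following properties.
\begin{itemize}
\item[(C1)] $|\log\ve|^{-1}e_\ve(Q_\ve)\,dx\rightharpoonup\kappa_*H^1|_{\Sl}$ in $\Omega$, where $\kappa_*=\frac\pi2s_*^2$. Locally, $\Sl$ is a finite union of segments, and an even number of them meet at any endpoint in $\Omega$.
\item[(C2)] $Q_\ve\to Q_0$ in $H^1_{\rm loc}(\Omega\setminus\Sl)$, and $Q_0$ minimizes the Dirichlet energy on balls in $\Omega\setminus\Sl$. Its singular set $\Spt$ is locally finite in $\Omega\setminus\Sl$. Away from $\Sl\cup\Spt$ the convergence is locally uniform, and $e_\ve(Q_\ve)$ is locally bounded by the small energy estimate of \cite{MZ}.
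\item[(C3)] $Q_0$ is non-orientable on small loops which link a segment of $\Sl$ once and avoid $\Spt$.
\end{itemize}
This is the counterpart of the theory of Lin-Rivi\`ere \cite{LR} and Bethuel-Brezis-Orlandi \cite{BBO} for complex-valued maps. It has been extended by Canevari-Orlandi \cite{CO} ($\Gamma$-convergence), Fu-Wang-Wang \cite{FWW} (uniform estimates), and Canevari-Fu-Wang \cite{CFW1,CFW2} (general vacuum manifolds, higher dimensions, and global minimizers).

Property (C2) gives no information on $Q_0$ at the lines. It allows infinitely many point defects in every neighborhood of $\Sl$, and it does not say that a disclination has an asymptotic profile. For circle-valued limits these questions reduce to a linear equation for the phase. No such reduction is available for $\R P^2$, and to our knowledge the questions have remained open. We answer them in this paper.

Use cylindrical coordinates $(\rho,\theta,y)$ about a line $\ell$, and set
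$$n_*(\theta)=\big(\cos\tfrac\theta2,\ \sin\tfrac\theta2,\ 0\big),\qquad P_R=s_*\big(Rn_*\otimes Rn_*-\tfrac13\mathbb I\big),\quad R\in SO(3).$$
We call $P_R$ a \emph{planar defect} with axis $\ell$. For $\ve>0$, the core of the disclinations is defined by
\begin{equation}\label{core}
Z_\ve=\big\{x:\ B_{L_0\ve}(x)\subset\Omega,\ \ E_\ve(Q_\ve,B_{L_0\ve}(x))>C_0L_0\ve\big\},
\end{equation}
where the constants $C_0,L_0$ are fixed in section 6. Here is our main result.

\begin{theorem}\label{main}
Assume {\rm({\bf H})}, and let $\Sl,\Spt,Q_0$ be as above.

\noindent{\rm(a)} $\Sl$ is a locally finite union of disjoint segments without endpoints in $\Omega$, and $\Spt$ is locally finite in $\Omega$. There is an absolute constant $r_0>0$ such that, if $\Sl$ meets a ball $B_r(x_0)\subset\Omega$ in a diameter, then $\Spt\cap B_{r_0r}(x_0)=\emptyset$.

\noindent{\rm(b)} In such a ball there is a map $y\mapsto R(y)\in SO(3)$, of class $C^\alpha$ for every $\alpha<1$, such that
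$$|Q_0-P_{R(y)}|\le C_\alpha s_*(\rho/r)^\alpha\quad\text{in }B_{r_0r}(x_0)\setminus\Sl.$$

\noindent{\rm(c)} $Z_\ve\to\Sl$ locally in the Hausdorff distance. For every compact $K\subset\Omega$ and $\delta\in(0,\frac14)$ there are $L,r_1>0$ such that the following holds for small $\ve$. If $x\in Z_\ve\cap K$ and $L\ve\le r\le r_1$, there is a planar defect $P$, with axis $\ell\ni x$, such that
\begin{itemize}
\item[{\rm(c1)}] $Z_\ve\cap B_r(x)$ lies within $\delta r$ of $\ell$, and $\ell\cap B_r(x)$ lies within $\delta r$ of $Z_\ve$;
\item[{\rm(c2)}] $|Q_\ve-P|\le\delta$ in $B_r(x)\cap\{\dist(\cdot,\ell)\ge\delta r\}$.
\end{itemize}
Moreover, every $x\in K$ with $\dist(x,\Sl)\le r_1/4$ and $\dist(Q_\ve(x),\N)>\delta$ lies within $L\ve$ of $Z_\ve$.
\end{theorem}

Thus, in a neighborhood of the lines which does not depend on $\ve$, every defect of $Q_\ve$ is within $O(\ve)$ of the core. The absence of branching in (a) also follows from \cite{CO} when the boundary datum is fixed. We include a short proof of it.

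Near a line, $Q_0$ lifts to a unit vector field which changes sign around $\ell$. We call a function $u(\rho,\theta,y)$, $\theta\in\R$, \emph{twisted} if $u(\rho,\theta+2\pi,y)=-u(\rho,\theta,y)$ and $u$ is locally $H^1$ away from $\ell$. All integrals are taken over $\theta\in[0,2\pi)$, and $B_r$ is centered at $0\in\ell$. A twisted map $n$ with values in $\Sp$ is \emph{minimizing} in $B_r$ if $\int_K|\nabla n|^2\le\int_K|\nabla v|^2$ for every twisted $\Sp$-valued $v$ which equals $n$ outside a compact set $K\subset B_r\setminus\ell$. Nothing is assumed about $n$ near $\ell$.

\begin{theorem}\label{reg}
There is an absolute constant $r_0>0$ such that every minimizing twisted map $n$ in $B_1$ is smooth in $B_{r_0}\setminus\ell$. There is a map $R:(-r_0,r_0)\to SO(3)$ such that, for every $\alpha<1$, $[R]_{C^\alpha}\le C_\alpha$ and
\begin{equation}\label{asym}
|n-R(y)n_*|+\rho\,|\nabla n-R(y)\nabla n_*|\le C_\alpha\rho^\alpha\quad\text{in }B_{r_0}\setminus\ell.
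\end{equation}
If $n$ is minimizing in $\R^3$, then $n=Rn_*$ for a constant $R\in SO(3)$.
\end{theorem}

Our scheme resembles, and our selection of annuli follows, the work of Bauman-Phillips-Wang \cite{BPW} on Ginzburg-Landau equations with weak anchoring. They prove a monotonicity inequality at the boundary for an energy containing a boundary term. They then select annuli on which the monotone quantity is almost constant, and deduce an $\eta$-compactness property which excludes defects up to the boundary. Here the line $\ell$ plays the part of the boundary. The corresponding energy is
\begin{equation}\label{ren}
\E(u,G)=\int_G\Big(|\nabla u|^2-\frac{|u|^2}{4\rho^2}\Big),
\end{equation}
where $G$ is invariant under rotations about $\ell$ and the integration in $\theta$ is performed first.

In \cite{BPW} smallness of the energy is a hypothesis. We have to prove it, by showing that every minimizing cone is some $Rn_*$. The Euler-Lagrange equation alone gives the following quantization, which is stated on the cylinder conformal to $\Sp\setminus\ell$.

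\begin{theorem}\label{quant}
Let $g:\R^2\to\Sp$ be a smooth harmonic map with $g(s,\theta+\pi)=-g(s,\theta)$, and suppose that $\mathcal I=\int_\R\big(\int_0^\pi(|\nabla g|^2-1)\,d\theta\big)ds$ is finite. Then
$$\mathcal I=8\pi\sum_{j=1}^N\sqrt{m_j^2-1}$$
for some $N\ge0$ and odd integers $m_j\ge3$. In particular, either $\mathcal I=0$ or $\mathcal I\ge16\sqrt2\,\pi$.
\end{theorem}

The proof uses the scattering theory and a trace identity for the sinh-Gordon equation, in the classical manner of \cite{AKNS,FT}. The integers $m_j$ correspond to the numbers of lobes of the bubbletons of Sterling-Wente \cite{SW}. Minimality gives a bound in the opposite direction.

\begin{theorem}\label{upper}
If $n$ is a minimizing twisted map in $\R^3$, then $\E(n,B_1)\le\frac{13}8\pi(4+\pi^2)$.
\end{theorem}

To prove this we deform $n$ by conformal dilations of the target, an idea from \cite{BCL}. The center of dilation has to turn with $\theta$, and we average over its position. The two theorems exclude all nontrivial cones, because
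\begin{equation}\label{gap}
\tfrac{13}8\pi(4+\pi^2)<70.9<71<16\sqrt2\,\pi.
\end{equation}

Section 2 contains the comparison maps and a first bound on $\E$. In section 3 we prove the monotonicity inequality along the line and Theorem \ref{upper}. Theorem \ref{quant} is proved in section 4. Section 5 establishes the $\eta$-compactness property and Theorem \ref{reg}. Section 6 contains the proof of Theorem \ref{main}.

\section{Estimate of the renormalized energy}

In this section we construct comparison maps. A set or function is \emph{symmetric} if it is invariant under rotations about $\ell$. We write $A\lesssim B$ for $A\le CB$, and $[t]=\min\{1,\max\{t,0\}\}$.

A twisted function has Fourier modes $e^{i\mu\theta}$ with $\mu\in\frac12+\mathbb Z$. Let $\Pi$ be the projection onto $\mu=\pm\frac12$. Then $\E(\cdot,G)$ is a nonnegative quadratic form, and
\begin{equation}\label{equiv}
\E(u,G)\ \asymp\ \int_G|\partial_\rho u|^2+|\partial_yu|^2+\rho^{-2}|\partial_\theta(u-\Pi u)|^2.
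\end{equation}
In particular $\E(u-Rn_*,G)=\E(u,G)$.

\begin{lemma}\label{frame}
Let $G$ be obtained by rotating a Lipschitz domain compactly contained in the half plane $\{\rho>0\}$. For each twisted $\Sp$-valued $n$ there is $R\in SO(3)$ such that
$$\int_G\rho^{-2}|n-Rn_*|^2\le C\,\E(n,G).$$
The constant is invariant under dilations. It is uniform over the rings $\{d(y)<\rho<2d(y),\ y\in I\}$, where $d$ is $1$-Lipschitz and comparable to $|I|$ on the interval $I$.
\end{lemma}
\pf By \eqref{equiv} and Poincar\'e's inequality, the estimate holds with $Rn_*$ replaced by $v=A\cos\frac\theta2+B\sin\frac\theta2$, for constant vectors with $|A|,|B|\le2$. Since $|n|=1$, the mean square of
$$|v|^2-1=\tfrac12(|A|^2+|B|^2-2)+\tfrac12(|A|^2-|B|^2)\cos\theta+A\cdot B\sin\theta$$
is bounded by a multiple of the mean square of $n-v$. So is the squared distance from $(A,B)$ to the orthonormal pairs. \qed

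We call $R$ a \emph{frame} of $n$ on $G$. If two rings $G,G'$ of size $h$ overlap in a ring of comparable size, their frames satisfy
\begin{equation}\label{frames}
h\,|R-R'|^2\lesssim\E(n,G\cup G').
\end{equation}
The next lemma is a twisted version of the projection argument of Hardt-Kinderlehrer-Lin \cite{HKL}.

\begin{lemma}\label{interp}
Let $n,v$ be twisted and $\Sp$-valued. Let $\chi$ be symmetric and locally Lipschitz off $\ell$, with values in $[0,1]$, and put $\Sigma=\{0<\chi<1\}$. If the right side below is finite, there is a twisted $\Sp$-valued $w$, equal to $n$ on $\{\chi=0\}\cup\{n=v\}$ and to $v$ on $\{\chi=1\}$, with
$$\E(w,\Sigma)\lesssim\E(n,\Sigma)+\E(v,\Sigma)+\int_\Sigma\big(|\nabla\chi|^2+\rho^{-2}\big)|n-v|^2.$$
\end{lemma}
\pf Denote the right side by $X$. Put $u=(1-\chi)n+\chi v$ and $D=1-|u|^2=\chi(1-\chi)|n-v|^2$. Since $\chi$ is symmetric, $\E(u,\Sigma)\lesssim X$.

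For $|p|\le\frac12$, let $\pi_p$ be the radial retraction from $p$ onto $\Sp$. Then $\pi_{-p}(-u)=-\pi_p(u)$. For $|u|\le1$ we can write $\pi_p(u)=u+(1-|u|^2)H(u,p)$, with $|H|\lesssim1$ and $|\nabla H|\lesssim|u-p|^{-1}$.

Take $p(x)=tRn_*(\theta)$, with $(t,R)$ random and such that each $p(x)$ is uniformly distributed in the ball of radius $\frac12$. Set $w=\pi_p(u)$. Along almost every line $u$ is absolutely continuous, and almost surely $u-p$ does not vanish on that line. Hence the chain rule applies, and
$$|\nabla(w-u)|\lesssim|\nabla D|+D\,\frac{|\nabla u|+\rho^{-1}}{|u-p|}.$$
The expectation of $|u-p|^{-2}$ is bounded. Also $|\nabla D|\lesssim|\nabla\chi||n-v|+|\nabla(n-v)|$, and $\int_\Sigma|\nabla(n-v)|^2\lesssim X$. Finally $|\partial_\theta\Pi u|\lesssim1$ and $D\lesssim|n-v|$, so \eqref{equiv} gives $\int_\Sigma D^2(|\nabla u|^2+\rho^{-2})\lesssim X$. Therefore $\int_\Sigma|\nabla(w-u)|^2\lesssim X$ for some $(t,R)$. Now use $\E(w)\le2\E(u)+2\E(w-u)$. \qed

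In the following construction the value of the constant matters. Put
$$\Lambda=1+\frac{\pi^2}4,\qquad J(\phi)=\int_{\{\phi<1\}}\Big(|\nabla\phi|^2+\frac{\phi^2}{4\rho^2}\Big).$$

\begin{lemma}\label{mobius}
Let $\phi$ be symmetric and locally Lipschitz off $\ell$, with values in $[0,1]$ and $J(\phi)<\infty$. Let $n$ be twisted and $\Sp$-valued, with $\E(n,\{\phi>0\})<\infty$. Then there is a twisted $\Sp$-valued $v$, equal to $n$ on $\{\phi=0\}$, such that
$$\E(v,\{\phi>0\})\le\E(n,\{0<\phi<1\})+\Lambda J(\phi).$$
\end{lemma}
\pf For $|p|\le1$ and $n\in\Sp\setminus\{-p\}$, set
$$\mathcal M(p,n)=p+\kappa\,(n+p)\in\Sp,\qquad\kappa=\frac{1-|p|^2}{|n+p|^2}.$$
For $|p|<1$ this is a conformal map of $\Sp$ with factor $\kappa$. We have $\mathcal M(0,n)=n$, and $\mathcal M(p,n)=p$ if $|p|=1$. Moreover $\mathcal M(Op,On)=O\mathcal M(p,n)$ for $O\in O(3)$.

Let $(b,b')$ be an orthonormal pair and $p=Tb$, $0<T<1$. Differentiation gives
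$$|\partial_p\mathcal M[b]|^2=\frac{4\kappa^2(1-(n\cdot b)^2)}{(1-T^2)^2},\qquad|\partial_p\mathcal M[b']|^2=(1+\kappa)^2-\frac{4\kappa^2(n\cdot b')^2}{1-T^2}.$$
Let $\langle\cdot\rangle$ denote the average over all such pairs, so that $n\cdot b$ is uniformly distributed in $[-1,1]$. With $\tau=\log\frac{1+T}{1-T}$, we find $\langle\kappa^2\rangle=1$, $\langle\kappa\rangle=(1-T^2)\tau/(2T)$, and
\begin{align*}
\langle|\partial_p\mathcal M[b]|^2\rangle&=\gamma(T):=\frac{(1+T^2)\tau-2T}{T^3}=2\sum_{j\ge0}\Big(\frac1{2j+1}+\frac1{2j+3}\Big)T^{2j}\ge\frac83,\\
\langle|\partial_p\mathcal M[b']|^2\rangle&=2+(1-T^2)\Big(\frac\tau T-\frac\gamma2\Big)=2+(1-T^2)\sum_{j\ge0}\frac{2T^{2j}}{(2j+1)(2j+3)}\le\frac83.
\end{align*}
Put $\lambda_0=\int_0^1\sqrt\gamma$. Termwise integration gives $\lambda_0^2\le\int_0^1\gamma=2(\frac{\pi^2}8+\frac12)=\Lambda$. Define $T(x)\in[0,1]$ by $\int_0^{T}\sqrt\gamma=\lambda_0\phi(x)$. Then $T$ is locally Lipschitz off $\ell$, and
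$$\gamma(T)|\nabla T|^2=\lambda_0^2|\nabla\phi|^2,\qquad\tfrac83T^2\le\lambda_0^2\phi^2.$$

For $R\in SO(3)$ put $b=Rn_*$, $b'=2R\,\partial_\theta n_*$ and $v=\mathcal M(Tb,n)$. This map changes sign under $\theta\mapsto\theta+2\pi$. Along a line on which $n$ is absolutely continuous, $n+b$ does not vanish for almost every $R$. Indeed, a rectifiable curve is covered by $O(1/h)$ balls of radius $h$, each of which excludes a set of rotations of measure $O(h^2)$. Thus, for almost every $R$, the map $v$ is absolutely continuous on almost every coordinate line and obeys the chain rule.

On $\{\phi=1\}$ we have $v=Rn_*$, which contributes nothing to $\E$. On $\{0<\phi<1\}$, average over $R$. The products of $\partial_n\mathcal M[\partial_in]$ and $\partial_p\mathcal M[\partial_i(Tb)]$ have mean zero, since the rotation by $\pi$ about $n$ reverses $\partial_in$ and preserves the law of $(b,b')$. As $\nabla T\perp\nabla\theta$, we obtain
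$$\langle|\nabla v|^2\rangle\le|\nabla n|^2+\gamma(T)|\nabla T|^2+\frac83\,\frac{T^2}{4\rho^2}\le|\nabla n|^2+\Lambda\Big(|\nabla\phi|^2+\frac{\phi^2}{4\rho^2}\Big).$$
Subtract $1/(4\rho^2)$ and integrate over circles. The resulting quantities are nonnegative, so Tonelli's theorem provides a suitable $R$. \qed

\begin{corollary}\label{finite}
If $n$ is minimizing in $B_1$ and $r<1$, then $\E(n,B_r)\le C(r)$.
\end{corollary}
\pf Take $\phi=[1-A(|x|-r)/\rho]\,[\rho/h-1]$, with $A=A(r)$ so large that $\phi$ has compact support in $B_1\setminus\ell$. The set $\{0<\phi<1\}$ lies in
$$\{r<|x|<r+\rho/A\}\cup\{h<\rho<2h,\ |x|<1\},$$
and $|\nabla\phi|\le C(r)/\rho$ there. Hence $J(\phi)\le C(r)$, uniformly in $h$. Minimality and Lemma \ref{mobius} give $\E(n,B_r\cap\{\rho>2h\})\le\Lambda J(\phi)$. Let $h\to0$. \qed

\section{Monotonicity inequality along the line}

We first show that comparison maps may be allowed to differ from $n$ near the line. Write $T(h,L)=\{\rho<h,\ |y|<L\}$.

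\begin{lemma}\label{across}
Let $n$ be minimizing in $B_1$. If $v$ is twisted, $\Sp$-valued, and equal to $n$ outside $\overline{B_r}$, where $r<1$, then $\E(n,B_r)\le\E(v,B_r)$.
\end{lemma}
\pf We may assume $\E(v,B_r)<\infty$. Fix $L\in(r,1)$, and divide $(-L,L)$ into intervals $I_j$ of small length $h$. By Corollary \ref{finite},
$$\omega:=h+\E(n,T(2h,L))+\E(v,T(2h,L))\to0\quad\text{as }h\to0.$$
Let $R_j^n,R_j^v$ be frames of $n,v$ on $\{h<\rho<2h,\ y\in I_j\cup I_{j+1}\}$, chosen equal on the rings where $n=v$. Put $G_j=R_j^v(R_j^n)^{-1}$. By \eqref{frames} and the Cauchy-Schwarz inequality, $h\sum|G_{j+1}-G_j|\lesssim\omega^{1/2}$.

Define bounded elements $a_j\in\mathfrak{so}(3)$ as follows. The first and the last two are $0$. For the others, set $a_{j+1}=a_j$ if $|e^{a_j}-G_{j+1}|\le\omega^{1/4}$, and otherwise let $a_{j+1}$ be a logarithm of $G_{j+1}$. The number $N$ of changes satisfies $hN\lesssim\omega^{1/4}$. Let $a(y)$ interpolate affinely from $a_j$ to $a_{j+1}$ on $I_{j+1}$, and vanish on the two end intervals. Then $h^2\int|a'|^2\lesssim hN$.

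Choose a logarithmic cut-off $\zeta(\rho)\in[0,1]$, equal to $0$ near $\rho=0$ and to $1$ for $\rho\ge h$, with $\int\zeta'^2\rho\,d\rho\le\omega$. Set $A=\exp(\zeta(\rho)a(y))$. Since $A$ is a rotation independent of $\theta$,
$$\E(An,T(2h,L))\le2\E(n,T(2h,L))+C\int_{T(2h,L)}|\nabla A|^2\lesssim\omega^{1/4}.$$
On the shell $\{h<\rho<2h,\ |y|<L\}$ we have
$$\int\rho^{-2}|An-v|^2\lesssim\omega+\omega^{1/2}+hN\lesssim\omega^{1/4}.$$
Lemma \ref{interp} joins $An$ to $v$ across the shell at a cost $O(\omega^{1/4})$. Near $|y|=L$ both maps equal $n$. The resulting map differs from $n$ only in a compact subset of $B_1\setminus\ell$. Hence $\E(n,B_r)\le\E(v,B_r)+C\omega^{1/4}$, and we let $h\to0$. \qed

Set $\Theta(r)=r^{-1}\E(n,B_r)$.

\begin{theorem}\label{mono}
If $n$ is minimizing in $B_1$, then for $0<r<r'<1$,
$$\Theta(r')-\Theta(r)\ge\int_{B_{r'}\setminus B_r}|x|^{-1}\Big|\frac{\partial n}{\partial|x|}\Big|^2.$$
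\end{theorem}
\pf For almost every $r$, apply Lemma \ref{across} with $v(x)=n(rx/|x|)$ in $B_r$. This gives
$$\E(n,B_r)\le r\Big(\frac d{dr}\E(n,B_r)-\int_{\partial B_r}\Big|\frac{\partial n}{\partial|x|}\Big|^2\Big).$$
Divide by $r^2$ and integrate. \qed

Next we show that $\E$ cannot concentrate on $\ell$.

\begin{lemma}\label{tube}
There is $\beta>0$ with the following property. If $n$ is minimizing in a ball $B_r\supset\overline{T(2h,L)}$ and $L\ge4h$, then
$$\E(n,T(\delta,L-2h))\lesssim(\delta/h)^\beta\,\E(n,T(2h,L)),\qquad0<\delta\le h.$$
\end{lemma}
\pf Suppose for the moment only that $L\ge2h$. Put $d(y)=\min\{h,L-|y|\}$ and $\Sigma=\{d(y)<\rho<2d(y),\ |y|<L\}$. Divide $(-L,L)$ into countably many consecutive intervals $I_j$ on which $d\asymp|I_j|$. Let $R_j$ be a frame of $n$ on the part of $\Sigma$ over $I_j\cup I_{j+1}$. Let $R(y)$ run along a shortest geodesic from $R_j$ to $R_{j+1}$ on $I_{j+1}$. By Lemma \ref{frame} and \eqref{frames}, the map $v=R(y)n_*$ satisfies
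$$\E(v,\{\rho<2d\})+\int_\Sigma\rho^{-2}|n-v|^2\lesssim\E(n,\Sigma).$$
Apply Lemma \ref{interp} with $\chi=[2-\rho/d]$, and then Lemma \ref{across}. We obtain $\E(n,\{\rho<d\})\lesssim\E(n,\Sigma)$.

Now $T(h,L-h)\subset\{\rho<d\}$ and $\Sigma\subset T(2h,L)\setminus T(h,L-h)$. Filling the hole gives
$$\E(n,T(h,L-h))\le\vartheta\,\E(n,T(2h,L))$$
with an absolute $\vartheta<1$. Iterate this with $h/2,h/4,\dots$ \qed

\begin{lemma}\label{compact}
Let $n_i$ be minimizing in $B_1$. A subsequence converges in $H^1_{\rm loc}(B_1\setminus\ell)$ to a minimizing map $n$, and $\E(n_i,B_r)\to\E(n,B_r)$ for every $r<1$.
\end{lemma}
\pf By Corollary \ref{finite}, a subsequence converges weakly in $H^1_{\rm loc}$ and strongly in $L^2_{\rm loc}$ off $\ell$. Let $v=n$ outside a symmetric compact set $K\subset B_1\setminus\ell$, and let $\delta>0$. Take many disjoint symmetric shells around $K$. Along a subsequence, one of them carries at most $\delta$ of $\E(n_i)+\E(n)$. Join $v$ to $n_i$ across this shell by Lemma \ref{interp}. If $K'\supset K$ is the region enclosed by the shell, then
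$$\limsup_{i\to\infty}\E(n_i,K')\le\E(v,K')+C\delta.$$
Together with lower semicontinuity, this proves that $n$ is minimizing. The choice $v=n$ gives strong convergence. Finally, Lemma \ref{tube} shows that the energy of $n_i$ in thin tubes is uniformly small. \qed

\noindent{\bf Proof of Theorem \ref{upper}.} In the half plane $\{\rho>0\}$, write $\rho=r\sin\vartheta$ and $y=r\cos\vartheta$. For $r\ge1$ put
$$\psi=\frac2\pi\sum_{j\ {\rm odd}}I_j\,r^{-j}\sin j\vartheta,\qquad I_j=\int_0^\pi\sin j\vartheta\,\sqrt{\sin\vartheta}\,d\vartheta.$$
This function is harmonic in $(\rho,y)$, equals $\sqrt\rho$ on $r=1$, and vanishes on the axis and at infinity. Since $\sqrt\rho$ is superharmonic, $0<\psi<\sqrt\rho$ for $r>1$.

Let $\phi=\psi/\sqrt\rho$ outside $B_1$ and $\phi=1$ in $B_1$. Outside $B_1$,
$$\rho|\nabla\phi|^2+\frac{\phi^2}{4\rho}=|\nabla\psi|^2-\partial_\rho\Big(\frac{\psi^2}{2\rho}\Big).$$
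Integrating first in $\rho$, we find
$$J(\phi)=2\pi\Big(\iint|\nabla\psi|^2\,d\rho\,dy+1\Big)=4\sum_{j\ {\rm odd}}jI_j^2+2\pi.$$
Integration of the derivative of $\sin^{3/2}\vartheta\,\sin(j+1)\vartheta$ gives $(2j+5)I_{j+2}=(2j-1)I_j$. Consequently
$$8jI_j^2=(2j+1)^2I_j^2-(2j+5)^2I_{j+2}^2,\qquad\sum_{j\ {\rm odd}}jI_j^2\le\frac98I_1^2.$$
By the Cauchy-Schwarz inequality, $I_1^2\le\int_0^\pi\sin\vartheta\,d\vartheta\int_0^\pi\sin^2\vartheta\,d\vartheta=\pi$. Hence $J(\phi)\le\frac{13}2\pi$.

Since $\phi=O(r^{-3/2})$, cutting it off at a large radius changes $J$ by an arbitrarily small amount. Lemmas \ref{mobius} and \ref{across} now give $\E(n,B_1)\le\frac{13}2\pi\Lambda$. \qed

\section{Quantization of the energy of harmonic cylinders}

This section is devoted to the proof of Theorem \ref{quant}. We write $\oint$ for $\int_0^\pi d\theta$.

\medskip
\noindent{\bf Step 1}. {\it Reduction to the sinh-Gordon equation.} The contribution to $\mathcal I$ of a strip of unit length tends to zero as the strip moves to infinity. As in Lemma \ref{frame}, $g$ is therefore $H^1$-close on such strips to a unit speed great circle $R(\cos\theta,\sin\theta,0)$. By the small energy regularity theorem, it is close in every $C^j$ norm.

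The Hopf differential is holomorphic and periodic, and it tends to the same constant at both ends. It is therefore constant:
$$|g_\theta|^2-|g_s|^2=1,\qquad g_s\cdot g_\theta=0.$$
Put $e_1=g_\theta/|g_\theta|$ and $e_2=g\times e_1$. There is a smooth function $w$ with
$$g_\theta=\mathsf Ce_1,\qquad g_s=\mathsf Se_2,\qquad\mathsf C=\cosh w,\quad\mathsf S=\sinh w.$$
The $e_2$-components of $g_{s\theta}=g_{\theta s}$ and of the harmonic map equation give $e_2\cdot de_1=w_\theta\,ds-w_s\,d\theta$. Taking the exterior derivative yields
\begin{equation}\label{sg}
\Delta w+\mathsf{SC}=0,\qquad w(s,\theta+\pi)=-w(s,\theta),\qquad\mathcal I=2\int_\R\oint\mathsf S^2\,ds.
\end{equation}
Moreover $w\to0$ with all derivatives as $|s|\to\infty$.

\medskip
\noindent{\bf Step 2}. {\it Exponential decay.} By \eqref{sg}, $\oint(w_s^2-w_\theta^2+\mathsf S^2)$ does not depend on $s$. Hence
\begin{equation}\label{ham}
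\oint(w_\theta^2-w_s^2)=\oint\mathsf S^2.
\end{equation}
Let $D=-\partial_\theta^2-1$. On antiperiodic functions, $D\ge0$ and $D^2\ge8D$. Put $q(s)=\oint wDw$. By \eqref{ham}, $q\ge\frac13\oint w^4$, and therefore $\|w(s,\cdot)\|_\infty\lesssim q^{1/4}$ for large $|s|$. Since $w_{ss}=Dw+O(|w|^3)$,
$$q''\ge2\oint wD w_{ss}\ge\oint(Dw)^2-C\oint w^6\ge8q-Cq^{3/2}.$$
Thus $q$ decays exponentially. So does $w$, and by elliptic estimates so do its derivatives.

\medskip
\noindent{\bf Step 3}. {\it The transmission coefficient.} Let $\sigma_1,\sigma_2,\sigma_3$ be the Pauli matrices. For $k,m\in\mathbb C$ with $m^2-k^2=1$, put
$$A=\tfrac12\big(im\mathsf S\sigma_1+iw_\theta\sigma_2+k\mathsf C\sigma_3\big),\qquad B=\tfrac12\big(-k\mathsf S\sigma_1-iw_s\sigma_2+im\mathsf C\sigma_3\big).$$
A direct computation gives $A_\theta-B_s+[A,B]=\frac i2(\Delta w+\mathsf{SC})\sigma_2=0$. We also have
\begin{equation}\label{sym}
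A(s,\theta+\pi)=\sigma_3A(s,\theta)\sigma_3,\qquad\sigma_2A(k,m)\sigma_2=A(-k,-m),\qquad\overline{A(k,m)}=A(\bar k,-\bar m).
\end{equation}

Let ${\rm Re}\,k\ge0$. By Step 2, the usual Volterra equations provide unique solutions $\psi^\pm$ of $\psi_s=A\psi$ with
$$e^{-ks/2}\psi^-\to(1,0)\ \text{ as }s\to-\infty,\qquad e^{ks/2}\psi^+\to(0,1)\ \text{ as }s\to+\infty.$$
They are smooth in $\theta$, continuous in $(k,m)$, and holomorphic for ${\rm Re}\,k>0$. The functions $(\partial_\theta-B)\psi^\pm$ solve the same equation in $s$, so by uniqueness they equal $\pm\frac{im}2\psi^\pm$. Hence $\Psi^\pm=e^{\mp im\theta/2}\psi^\pm$ solve both $\Psi_s=A\Psi$ and $\Psi_\theta=B\Psi$. Since $A$ and $B$ are traceless,
$$a(k,m)=\det(\Psi^-,\Psi^+)=\lim_{s\to+\infty}e^{-ks/2}\psi_1^-$$
is independent of $s$ and $\theta$. By \eqref{sym}, $a(\bar k,-\bar m)=\overline{a(k,m)}$, and
\begin{equation}\label{shift}
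\Psi^-(s,\theta+\pi)=e^{im\pi/2}\sigma_3\Psi^-(s,\theta),\qquad\Psi^+(s,\theta+\pi)=-e^{-im\pi/2}\sigma_3\Psi^+(s,\theta).
\end{equation}

Suppose that $a(k,m)=0$ and ${\rm Re}\,k>0$. Then $\Psi^-$ is a constant multiple of $\Psi^+$, and \eqref{shift} forces $e^{im\pi}=-1$. Thus
\begin{equation}\label{zeros}
k=\sqrt{m^2-1},\qquad|m|\in\{3,5,7,\dots\}.
\end{equation}

Now let $k\in i\R\setminus\{0\}$. There is also a solution $\widetilde\Psi^+$ of both equations which is asymptotic to $e^{(ks+im\theta)/2}(1,0)$ as $s\to+\infty$. It transforms under $\theta\mapsto\theta+\pi$ in the same way as $\Psi^-$. The constant $\det(\Psi^-,\widetilde\Psi^+)$ therefore equals $-e^{im\pi}$ times itself. Here $m\in(-1,1)\cup i\R$, so this constant vanishes and $\Psi^-=a(k,m)\widetilde\Psi^+$.

Apply the same fact to $(-k,-m)$, and use the second identity in \eqref{sym}. The solution asymptotic to $e^{-(ks+im\theta)/2}(0,1)$ as $s\to-\infty$ then equals $a(-k,-m)\Psi^+$. Its determinant with $\Psi^-$ is $1$, which gives
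\begin{equation}\label{unit}
a(k,m)\,a(-k,-m)=1,\qquad k\in i\R.
\end{equation}
The case $k=0$ follows by continuity.

\medskip
\noindent{\bf Step 4}. {\it Behavior for large $k$.} From now on let $m=m(k)=\sqrt{1+k^2}$ be the branch which is holomorphic in ${\rm Re}\,k>0$ and positive for $k>0$. It extends continuously to the imaginary axis. Put $\lambda=m+k$. Then $m-k=1/\lambda$, and $\lambda=2k+O(1/|k|)$ for large $k$.

Substitute $\psi^-=e^{w\sigma_2/2}\chi$. Since $e^{w\sigma_2}\sigma_3=\mathsf C\sigma_3+i\mathsf S\sigma_1$, we obtain
$$\chi_s=\frac12\Big[\Big(k-\frac{\mathsf S^2}\lambda\Big)\sigma_3+p\,\sigma_2+\frac{i\mathsf{SC}}\lambda\sigma_1\Big]\chi,\qquad p=iw_\theta-w_s.$$
With $\chi=e^{ks/2}(X,Y)$, this reads
$$X'=-\frac{\mathsf S^2}{2\lambda}X+\frac i2\Big(\frac{\mathsf{SC}}\lambda-p\Big)Y,\qquad Y'=\Big(-k+\frac{\mathsf S^2}{2\lambda}\Big)Y+\frac i2\Big(\frac{\mathsf{SC}}\lambda+p\Big)X.$$
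Here $(X,Y)\to(1,0)$ as $s\to-\infty$, and $a=X(+\infty)$. The coefficients other than $-k$ decay exponentially with their derivatives, uniformly for large $k$. Gronwall's inequality bounds $X$ and $Y$.

One integration by parts in the Duhamel formula for $Y$ gives $Y=O(1/|k|)$. Hence $X=1+O(1/|k|)$, uniformly in ${\rm Re}\,k\ge0$. A second integration by parts gives $Y=\frac{ip}{2k}+O(k^{-2})$ for real $k$. Therefore, for every $\theta$,
\begin{equation}\label{wkb}
a(k,m(k))=1+\frac1{4k}\int_\R(p^2-\mathsf S^2)\,ds+O(k^{-2}),\qquad k\to+\infty.
\end{equation}

\medskip
\noindent{\bf Step 5}. {\it The trace identity.} Define
$$\mathbf a(k)=a(k,m(k))\,a(k,-m(k))=a(k,m(k))\,\overline{a(\bar k,m(\bar k))}.$$
This function is holomorphic in ${\rm Re}\,k>0$, continuous on the closed half plane, and tends to $1$ at infinity. On the imaginary axis, \eqref{unit} gives $\mathbf a(k)\mathbf a(-k)=1$, while $\mathbf a(-k)=\mathbf a(\bar k)=\overline{\mathbf a(k)}$. Thus $|\mathbf a|=1$ there. By the maximum principle, $\mathbf a$ is a finite Blaschke product.

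Let $k_1,\dots,k_N$ be the zeros of $a(k,m(k))$, counted with multiplicity. They are real and have the form \eqref{zeros}. Hence
$$\mathbf a(k)=\prod_{j=1}^N\Big(\frac{k-k_j}{k+k_j}\Big)^2=1-\frac4k\sum_jk_j+O(k^{-2}).$$
For real $k$ we have $\mathbf a=|a|^2$. Comparison with \eqref{wkb} gives
$$\int_\R(w_\theta^2-w_s^2+\mathsf S^2)\,ds=8\sum_jk_j.$$
Integrate over $\theta\in(0,\pi)$, and use \eqref{ham} and \eqref{sg}. The result is $\mathcal I=8\pi\sum_jk_j$. \qed

\section{The $\eta$-compactness property along the line}

In this section we prove Theorem \ref{reg}. We begin with the classification of cones.

\begin{lemma}\label{cone}
If $n$ is minimizing in $\R^3$ and homogeneous of degree zero, then $\E(n,B_1)=0$.
\end{lemma}
\pf The singularities of $n$ off $\ell$ are isolated by \cite{SU}, so by homogeneity there are none. Thus the restriction of $n$ to $\Sp\setminus\ell$ is smooth and harmonic. Let $(\sigma,\theta)$ be Mercator coordinates on the sphere, and put $g(s,\theta)=n(2s,2\theta)$. By conformal invariance, $g$ satisfies the assumptions of Theorem \ref{quant}, with $\mathcal I=\E(n,B_1)$. Theorem \ref{upper} and \eqref{gap} force $\mathcal I=0$. \qed

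\begin{theorem}\label{eta}
For every $\eta>0$ there is $r_\eta>0$ such that $\Theta(r_\eta)\le\eta$ for every minimizing twisted map in $B_1$.
\end{theorem}
\pf Otherwise there are minimizing maps $n_i$ and radii $r_i\to0$ with $\Theta_i(r_i)>\eta$. By Corollary \ref{finite}, $\Theta_i(\frac12)\le C$.

We select a good annulus. Divide $[r_i,\frac12]$ into $N_i\to\infty$ intervals of the form $[t/A_i,tA_i]$, with $A_i\to\infty$. By Theorem \ref{mono}, one of them satisfies
$$\Theta_i(t_iA_i)-\Theta_i(t_i/A_i)\le C/N_i.$$
By Lemma \ref{compact}, a subsequence of $n_i(t_i\,\cdot)$ converges to a minimizing map in $\R^3$ for which $\Theta$ is constant and at least $\eta$. This map is homogeneous by Theorem \ref{mono}, which contradicts Lemma \ref{cone}. \qed

We record what smallness of $\Theta$ gives away from the line. Let $G\subset B_1\setminus\ell$ be a set as in Lemma \ref{frame}, let $R$ be a frame of $n$ on $G$, and let $G'\Subset G$. Then $\|n-Rn_*\|^2_{H^1(G)}\le C\,\E(n,G)$. If $\E(n,G)$ is small, then $n$ has small scaled energy on small balls centered in $G'$. By \cite{SU}, it is smooth near $\overline{G'}$, with uniform bounds. The difference $n-Rn_*$ then solves a linear elliptic system with uniformly smooth coefficients, so
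\begin{equation}\label{smooth}
\|n-Rn_*\|_{C^2(G')}\le C(G',G)\,\E(n,G)^{1/2}.
\end{equation}

\begin{lemma}\label{decay}
For every $t\in(0,\frac18)$ there is $\eta>0$ such that $\Theta(t)\le2t^2\Theta(1)$ whenever $n$ is minimizing in $B_1$ and $\Theta(1)\le\eta$.
\end{lemma}
\pf Suppose that the inequality fails for maps $n_i$ with $\Theta_i(1)=\delta_i^2\to0$. After a rotation of the target, the frame of $n_i$ on a fixed ring is the identity. Its frames on larger sets then differ from the identity by $O(\delta_i)$. By \eqref{smooth}, a subsequence of $\xi_i=(n_i-n_*)/\delta_i$ converges in $C^1_{\rm loc}(B_1\setminus\ell)$ to a map $\xi\perp n_*$.

We have $\E(\xi_i,G)=\delta_i^{-2}\E(n_i,G)$, so $\E(\xi,B_1)\le1$. The estimate in Lemma \ref{tube} is linear in the energy. Hence $\E(\xi_i,B_t)\to\E(\xi,B_t)$.

Write $\xi=2\xi^1\partial_\theta n_*+\xi^2e_3$, where $\xi^1$ is single valued and $\xi^2$ is twisted. The linearized equation and the energy are
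$$\Delta\xi^1=0,\qquad\Delta\xi^2+\frac{\xi^2}{4\rho^2}=0,\qquad\E(\xi,G)=\int_G|\nabla\xi^1|^2+\E(\xi^2,G).$$
Each Fourier coefficient $z(\rho,y)$ of $\xi^1$ or $\xi^2$ is thus a finite energy critical point, off $\ell$, of $\int|\nabla z|^2+\nu^2\rho^{-2}|z|^2$. Here either $\nu=0$ or $\nu\ge1$.

The line has zero capacity, so $z$ minimizes this energy for its own boundary values on each sphere. Separation of variables expresses $z$ as a sum of homogeneous solutions of degrees $\nu+j$, $j=0,1,\dots$, which are orthogonal for the energy. Degree zero corresponds to constants with $\nu=0$, which have no energy. All other degrees are at least $1$. Therefore $\E(\xi,B_t)\le t^3\E(\xi,B_1)\le t^3$. This contradicts $\Theta_i(t)>2t^2\delta_i^2$. \qed

\noindent{\bf Proof of Theorem \ref{reg}.} Fix $\alpha<1$, and choose $t$ with $2t^2\le t^{2\alpha}$. Apply Theorem \ref{eta} at a point $y\in\ell$ with $|y|\le\frac12$, and then iterate Lemma \ref{decay}. This gives
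$$r^{-1}\E(n,B_r(y))\le C_\alpha r^{2\alpha},\qquad0<r\le\tfrac14.$$
Let $R(y,r)$ be a frame of $n$ on the ring $\{\frac r2<\rho<4r,\ |y'-y|<2r\}$. The case $\alpha=\frac12$ and \eqref{smooth} show that $n$ is smooth in $B_{r_0}\setminus\ell$ for an absolute $r_0$. They also show that \eqref{asym} holds with $R(y,\rho)$ in place of $R(y)$.

By \eqref{frames}, $|R(y,r)-R(y',r')|\le C_\alpha r^\alpha$ if $|y-y'|\le r$ and $\frac r2\le r'\le r$. Thus $R(y)=\lim_{r\to0}R(y,r)$ exists, belongs to $C^\alpha$, and satisfies $|R(y)-R(y,r)|\le C_\alpha r^\alpha$. This proves \eqref{asym}.

If $n$ is minimizing in $\R^3$, Theorem \ref{eta} and scaling give $\Theta(r)\le\eta$ for all $r$ and $\eta$. Hence $\E(n,\R^3)=0$, and $n=Rn_*$ by Lemma \ref{frame}. \qed

\section{Proof of Theorem \ref{main}}

We need two facts about the limit in (C1)--(C3).

\begin{lemma}\label{limmin}
$Q_0$ minimizes the Dirichlet energy among maps $P\in H^1_{\rm loc}(\Omega\setminus\Sl,\N)$ which agree with it outside a compact set $K\subset\Omega\setminus\Sl$.
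\end{lemma}
\pf Choose a smooth open set $U$ with $K\subset U\Subset\Omega\setminus\Sl$ and $\partial U\cap\Spt=\emptyset$. Let $A\subset U\setminus K$ be a collar of $\partial U$ of small width $h$. Let $\chi$ be a cut-off equal to $1$ on $\partial U$ and to $0$ on $U\setminus A$. Denote the nearest point projection onto $\N$ by $\pi_\N$. Compare $Q_\ve$ with the map which equals $P$ in $U\setminus A$ and
$$\pi_\N\big((1-\chi)Q_0+\chi\pi_\N(Q_\ve)\big)+\chi\big(Q_\ve-\pi_\N(Q_\ve)\big)\quad\text{in }A.$$
By (C2), the energy of this map in $A$ is at most $Ch+o(1)$. Let $\ve\to0$ and then $h\to0$. \qed

\begin{lemma}\label{branch}
Every point of $\Sl$ is the center of a ball which meets $\Sl$ in a diameter.
\end{lemma}
\pf Suppose not. After a translation and a dilation, $\Sl\cap B_3$ consists of an even number of radii, two of which make an angle less than $\pi$. Let $p,p'$ be the unit directions of a pair with the smallest angle. The triangle $\triangle$ with vertices $0,p,p'$ meets the other radii only at $0$.

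Let $U$ be the $h$-neighborhood of $\triangle$. By (C1), the coarea formula and Fatou's lemma, there are arbitrarily small $h$ for which $\partial U\cap\Spt=\emptyset$ and, along a subsequence, $E_\ve(Q_\ve,\partial U)\le C|\log\ve|$ with $C$ independent of $h$. The set $\Sl$ crosses $\partial U$ at $(1+h)p$, at $(1+h)p'$, and at an even number of points within $O(h)$ of $0$. Away from these points, $e_\ve(Q_\ve)$ is locally bounded on $\partial U$.

Let $\nu=(p+p')/|p+p'|$, and let $A$ be a large constant. Cut $U$ by the planes $\{x\cdot\nu=Ah\}$ and $\{x\cdot\nu=p\cdot\nu-h\}$. Each plane separates the crossing points into two sets of even cardinality. By (C3), the boundary loop of each cut is orientable. We can therefore fill both cuts by maps with bounded energy density.

Next cut the piece containing $[p,p']$ by two planes orthogonal to this segment, at distance $Ah$ from its ends. Each new loop encloses one crossing point and is non-orientable. Fill these two cuts by maps which, near $[p,p']$, are planar defects about this segment, truncated linearly at radius $\ve$. Each filling has energy $\kappa_*|\log\ve|+O(1)$. If $z$ denotes the position relative to the segment, the integral of $|z|^2e_\ve$ over each filling is $O(1)$.

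We now have five convex pieces with data on their boundaries. Extend the data into each piece as a map homogeneous of degree zero about a central point.
\begin{itemize}
\item The three pieces of diameter $O(h)$ cost at most $Ch|\log\ve|$.
\item The middle piece of the triangle costs $O(1)$.
\item In the long piece, use the midpoint of $[p,p']$. The cone of height $l\le\frac12|p-p'|$ over an end face $F$ has energy at most $l\int_F(1+l^{-2}|z|^2)e_\ve$. The rest of this piece costs $O(1)$.
\end{itemize}
The terms $O(1)$ may depend on $h$. By minimality and (C1), we obtain $2\kappa_*\le\kappa_*|p-p'|+Ch$. This is false for small $h$. \qed

\noindent{\bf Proof of Theorem \ref{main}.} Suppose that $\Sl\cap B_r(x_0)$ is a diameter, contained in $\ell$. Removing the discrete set $\Spt$ does not change the fundamental group of $B_r(x_0)\setminus\ell$. By (C3), $Q_0=s_*(n\otimes n-\frac13\mathbb I)$ for a twisted map $n$. Since $|\nabla Q_0|^2=2s_*^2|\nabla n|^2$, Lemma \ref{limmin} shows that $n$ is minimizing. Parts (a) and (b) follow from Theorem \ref{reg} and Lemma \ref{branch}.

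We prove (c) in three steps. Put $\Phi_\ve(x,r)=r^{-1}E_\ve(Q_\ve,B_r(x))$, which is nondecreasing in $r$ by \cite{MZ}. We use the clearing-out property \cite[Proposition 8]{C2}: there are $\eta_0,\ve_0,C_0>0$ such that, for $B_r(x)\subset\Omega$ and $\ve\le\ve_0r$,
\begin{equation}\label{clear}
\Phi_\ve(x,r)\le\eta_0\log(r/\ve)\quad\Longrightarrow\quad\Phi_\ve(x,r/2)\le C_0.
\end{equation}
Let $N_0$ be a number of unit balls, centered in $B_4$, which suffices to cover $B_4$. In \eqref{core} we take this $C_0$, and we choose $L_0\ge1/\ve_0$ with $N_0C_0\le\eta_0\log L_0$.

\medskip
\noindent{\bf Step 1}. {\it Convergence of the core.} Let $B_{2r}(x)\subset\Omega$ and $r\ge8L_0\ve$. We claim that
\begin{equation}\label{Z}
x\in Z_\ve\ \Longrightarrow\ \Phi_\ve(x,r)>\eta_0\log(r/\ve),\qquad Z_\ve\cap B_r(x)=\emptyset\ \Longrightarrow\ \Phi_\ve(x,r/8)\le C_0.
\end{equation}
The first assertion follows from \eqref{clear} and monotonicity.

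For the second, put $s_j=2^jL_0\ve$. We show that $\Phi_\ve(\cdot,s_j)\le C_0$ in $B_{r-4s_j}(x)$ as long as $4s_j<r$. This holds for $j=0$. If it holds for $j$, a covering gives $\Phi_\ve(\cdot,4s_j)\le N_0C_0$ in $B_{r-8s_j}(x)$. Then \eqref{clear} gives the case $j+1$. Taking $s_j\in[r/8,r/4)$ proves the claim.

By \eqref{Z} and (C1), $Z_\ve\to\Sl$ locally in the Hausdorff distance. The same conclusion holds for every rescaled sequence satisfying ({\bf H}) in which the rescaled parameter tends to zero.

\medskip
\noindent{\bf Step 2}. {\it Only one line appears at intermediate scales.} Let $\ve_i\to0$ and $x_i\to x_0\in\Sl$. Put $N_i(t)=\Phi_{\ve_i}(x_i,t)/\log(t/\ve_i)$. We claim that
\begin{equation}\label{one}
\limsup_{i\to\infty}N_i(t_i)\le2\kappa_*\qquad\text{whenever }t_i\to0\text{ and }t_i/\ve_i\to\infty.
\end{equation}
By Lemma \ref{branch} and (C1), there is $t_0>0$ such that $N_i\to2\kappa_*$ locally uniformly on $(0,t_0]$. Suppose that $N_i(t_i)\ge2\kappa_*+\gamma$ along a subsequence, with $0<\gamma<\kappa_*$. Let $t_i'\in[t_i,t_0]$ be the largest radius with $N_i(t_i')=2\kappa_*+\gamma$. Then $t_i'\to0$.

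The maps $Q_{\ve_i}(x_i+t_i'\,\cdot)$, with parameter $\ve_i/t_i'$, satisfy ({\bf H}) on every ball. By (C1), Lemma \ref{branch} and a diagonal argument, their limiting set $\Sigma$ is a union of disjoint complete lines. The choice of $t_i'$ gives
$$\kappa_*H^1(\Sigma\cap B_\varrho)\le(2\kappa_*+\gamma)\varrho\quad\text{for all }\varrho\ge1.$$
So $\Sigma$ contains at most one line, and $H^1(\Sigma\cap\overline{B_1})\le2$. This contradicts $N_i(t_i')=2\kappa_*+\gamma$.

\medskip
\noindent{\bf Step 3}. {\it Conclusion.} If (c1) or (c2) were false, there would be counterexamples with $\ve_i\to0$, $x_i\in Z_{\ve_i}\cap K$, $r_i\to0$ and $r_i/\ve_i\to\infty$. By Step 1 we may assume that $x_i\to x_0\in\Sl$.

By \eqref{one}, the maps $Q_{\ve_i}(x_i+r_i\,\cdot)$ satisfy ({\bf H}) on every ball. As in Step 2, their limiting set contains at most one line. By \eqref{Z} it is a line $\ell$ through $0$, and the rescaled cores converge to $\ell$. The limit map lifts to a minimizing twisted map in $\R^3$. By Theorem \ref{reg}, it is a planar defect. It has no point singularities, so (C2) gives locally uniform convergence off $\ell$. Thus (c1) and (c2) hold for large $i$, which is a contradiction.

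For the last assertion, apply what we have proved to a compact neighborhood of $K$, and decrease $r_1$ if necessary. Let $x\in K$ satisfy $\dist(x,\Sl)\le r_1/4$, and put $d=\dist(x,Z_\ve)$. For small $\ve$ we have $d\le r_1/2$. Suppose that $d>L\ve$. Apply (c1) and (c2), with $r=2d$, at a point $x'\in Z_\ve$ with $|x-x'|$ sufficiently close to $d$. By (c1), $\dist(x,\ell)\ge d-\delta r>\delta r$. Hence (c2) gives $\dist(Q_\ve(x),\N)\le\delta$. This completes the proof. \qed

Theorem \ref{main} does not settle the following questions.

\begin{remark}{\rm
(a) Our results stop at the scale $\ve$. At that scale, is $Q_\ve$ close to a two dimensional solution at every point of the core?\\
(b) Can point defects accumulate at a point where a disclination meets $\partial\Omega$, under strong or weak anchoring?\\
(c) Lemma \ref{cone} relies on the target being covered by $\Sp$. For which other vacuum manifolds does it remain true?}
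\end{remark}

\end{document}
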